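# Hodge theory and small eigenvalues for degenerating projective manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hodge Laplace operator of a complex projective manifold that degenerates to a variety with arbitrary singularities. We prove that, in every dimension and every degree, the positive eigenvalues are at least $c/\log(1/\delta)$, where $\delta$ is the distance to the discriminant. This bound is optimal. For isolated singularities we count the small eigenvalues and show that they all have exactly this order. We deduce a $\partial\bar\partial$-lemma with logarithmic loss and a bound for the spectral gap in terms of the arithmetic height.

**Contents.** 1. Introduction. 2. Degenerating families. 3. Hodge theory of hyperplane sections. 4. Analysis on the thin tube. 5. The spectral gap. 6. Isolated singularities. Appendix A. Asymptotics of Hodge norms.

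## 1. Introduction

Let $X_b\subset\mathbb P^M$ be a projective manifold with the Fubini–Study metric, moving in an algebraic family. As $b$ approaches the discriminant, $X_b$ tends to a singular variety. The limit may be reducible or non reduced, and its singular strata may have any dimension. Cones and horns are the simplest metric models of such singularities [Che], and the Hodge theory and analytic torsion of horns are studied in [Spr].

A standard route to the torsion of a singular or open space is to approximate it by closed manifolds. The delicate point is then the size of the *small eigenvalues*, the positive eigenvalues of the Hodge Laplace operator that tend to zero (see for instance [MR]). In real geometry they are typically powers of the parameter. A separating neck $dx^2+(x^2+\epsilon^2)^\kappa\tilde g$ with $m$-dimensional section, closing up to two horns, produces an eigenvalue $O(\epsilon^{\kappa m-1})$ if $\kappa m>1$.

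For complex degenerations, the known results concern functions. Gromov [Gro] gave a lower bound by a power of the parameter, and Yoshikawa [Yos] proved continuity of the spectrum for reduced limits. Dai and Yoshikawa [DY] found the exact order $1/\log(1/|t|)$ for reduced degenerations of curves. Cao [Cao] has treated functions in higher dimension. (These two preprints are quoted from memory.)

For forms, the general lower bounds require control of the injectivity radius [BMT], which here decays like a power. On the limit variety, Grieser and Lesch [GL] treat isolated singularities away from the middle degrees. We know of no logarithmic bound for forms in all degrees in any dimension greater than one.

The aim of this paper is to prove such a bound, with no hypothesis on the singularities. Let $\lambda(X)$ be the least positive eigenvalue of the Hodge Laplace operator on forms of all degrees, and let $\Sigma$ be the discriminant. Theorem 5.1.1 states that, near $\Sigma$,

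$$
\lambda(X_b)\ \ge\ \frac{c}{\log\big(1/\operatorname{dist}(b,\Sigma)\big)} .
$$

The base may have any dimension, so one constant serves for a whole Hilbert scheme. The bound is optimal in every dimension and degree (Remark 5.1.2). The Dolbeault Laplacians are half the Hodge Laplacian, so it covers all the operators in the holomorphic analytic torsion of the bundles $\Omega^p$.

Two further theorems locate the small eigenvalues. Suppose the fibres have dimension $n$ and the singular locus of the limit has dimension $\sigma$. Then there are no small eigenvalues in degrees at most $n-\sigma-2$ (Theorem 5.2.1). For a degeneration with smooth total space and isolated critical points, the picture is complete (Theorem 6.1.1). All the small eigenvalues have order $1/\log(1/|t|)$, and there are exactly $m$, $2m$, $m$ of them in degrees $n-1$, $n$, $n+1$, where

$$
m=b_{n-1}(X_0^{\rm reg})-b_{n-1}(X_t).
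$$

The proof of the lower bound is an induction on the dimension. Every positive eigenvalue has a primitive eigenform $a$ of degree less than $n$. If the eigenvalue is too small, the Hodge–Riemann relations force the restriction of $a$ to a typical hyperplane section $H$ to carry a vanishing cohomology class of definite size (Section 3).

In Section 4 we glue two copies of the manifold along a very thin tube around $H$, obtaining a projective double cover. The vanishing class defines a cohomology class on the cover, and $da$ is essentially one of its representatives. This class lies in the image of the monodromy logarithm of the tube. The $SL_2$-orbit theorem of Cattani, Kaplan and Schmid [CKS] then bounds its norm from below. The norm estimates, the Lefschetz theory and the logarithmic cut off functions are classical. To our knowledge, their use to bound eigenvalues on forms is new.

We add two remarks on the scope of the results. The constants are not effective, and projectivity is used throughout. Also, for non isolated singularities we prove the optimal lower bound, but not that every small eigenvalue attains it.

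## 2. Degenerating families

### 2.1. Underlying geometry

**Definition 2.1.1.** A *projective family* consists of a projective variety $B$, possibly reducible, a closed subscheme $\mathcal X\subset\mathbb P^M\times B$, and a Zariski closed set $\Sigma\subset B$, such that $\mathcal X\to B$ is smooth of pure relative dimension $n$ over $B\setminus\Sigma$. Using the chordal distance in a projective embedding of $B$, we put

$$
\delta(b)=\min\{\tfrac12,\operatorname{dist}(b,\Sigma)\},\qquad \ell(b)=\log\frac1{\delta(b)} .
$$

The fibres $X_b$ carry the Fubini–Study form $\omega$, normalised to represent the hyperplane class. Their degrees and Betti numbers are bounded for $b\notin\Sigma$. The letters $c,C,A,A_j$ denote positive constants that depend only on the family. Cohomology has complex coefficients.

### 2.2. Square integrable forms

Let $\Delta=dd^*+d^*d$ on a closed manifold $X$. We write $\lambda_k(X)$ for its least positive eigenvalue in degrees at most $k$, and $\lambda(X)$ for the least one in all degrees. Both are $+\infty$ if $\dim X=0$. Every $k$-form splits as

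$$
\alpha=z+w,\qquad z\text{ closed},\quad w\text{ coexact},\qquad \|w\|^2\le\lambda_k(X)^{-1}\|d\alpha\|^2. \tag{2.1}
$$

The eigenvalues on coexact forms are the min-max values of $\|d\alpha\|^2/\operatorname{dist}(\alpha,\ker d)^2$. Hence uniformly equivalent metrics have uniformly comparable positive spectra.

The norm of a cohomology class is the least $L^2$ norm of a representative. Poincaré duality is an isometry for this norm. On a Kähler manifold it is the Hodge norm, up to dimensional constants on the Lefschetz components.

**Lemma 2.2.1.** *Let $X$ be compact Kähler of dimension $n$, and let $\lambda>0$ be an eigenvalue of $\Delta$ in degree $j$. Then $\lambda$ has an eigenform $a$ of degree $k\le\min\{j,n-1\}$ with*

$$
\|a\|=1,\qquad \|da\|^2=\lambda,\qquad \Big|\int_X a\wedge\bar a\wedge\omega^{n-k}\Big|=(n-k)!.
$$

*Proof.* Take a unit eigenform $a$ of least degree $k$, and of pure type. The operators $d^*$ and $\Lambda$ commute with $\Delta$ and lower the degree, so $a$ is coclosed and primitive. Thus $\|da\|^2=\lambda$. Since $\star da$ is a nonzero eigenform of degree $2n-k-1$, we have $k\le n-1$. The last formula is the pointwise Hodge–Riemann identity. ∎

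### 2.3. Polynomial bounds

We use the Łojasiewicz inequality [BCR, §2.6] in the following form. A semialgebraic function on $B\setminus\Sigma$ that is bounded on compact sets is at most $\delta^{-A}$ for some $A$. Indeed, its supremum over $\{\delta\ge\epsilon\}$ is a semialgebraic function of $\epsilon$, and so grows at most like a power. The same holds over any compact semialgebraic parameter set.

**Lemma 2.3.1.** *An eigenform $\alpha$ on $X_b$ with eigenvalue at most $1$ satisfies $\sup|\alpha|^2\le\delta(b)^{-A_1}\|\alpha\|^2$.*

*Proof.* Let $\rho(b)\le1$ be the supremum of the radii with the following property. In the affine chart centred at any of its points, $X_b$ contains a graph of slope at most $1$ over the ball of that radius in its tangent space. The function $\rho$ is semialgebraic and locally bounded below, so $\rho\ge\delta^A$. By the Cauchy estimates, the metric rescaled by $\rho^{-2}$ has uniformly bounded derivatives in these graphs. The interior elliptic estimates give the claim. ∎

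### 2.4. Pencils

Assume $n\ge1$. Let $V$ be the space of linear forms on $\mathbb C^{M+1}$, and let

$$
\Omega=\{h=(h_0,h_1)\in V\times V:\ 1\le|h_0|,|h_1|\le2\},
$$

with the normalised Lebesgue measure. For $x\in\mathbb P^M$, we evaluate $|h_i(x)|$ on a unit vector.

We call $h$ *transversal* to $X=X_b$ if $\{h_0=0\}$ meets $X$ transversally in a manifold $H$, and $\{h_1=0\}$ meets $H$ transversally in a manifold $Z$. In that case

$$
X'=\{(x,\xi)\in X\times\mathbb P^1:\ h_0(x)=\xi\,h_1(x)\}
$$

is the blow up of $X$ along $Z$. We give it the metric induced by $\mathbb P^M\times\mathbb P^1$. The projection $\pi:X'\to\mathbb P^1$ has fibre $H$ over $0$.

Let $\Sigma'\subset B\times V\times V$ be the Zariski closed set where $b\in\Sigma$ or $h$ is not transversal. For $s=(b,h)$ put

$$
\delta_s=\min\{\tfrac12,\operatorname{dist}(s,\Sigma')\},\qquad \ell_s=\log(1/\delta_s).
$$

Then $\delta_s\le\delta(b)$. For $h\in\Omega$, the map $\pi$ is a submersion over $\{|\xi|\le\delta_s/4\}$, because there $(b,h_0-\xi h_1,h_1)\notin\Sigma'$.

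The sections $H$ form a projective family over $B\times\mathbb P(V)$. The distance from $(b,[h_0])$ to its discriminant is at least $c\,\delta_s$.

**Lemma 2.4.1.** *There is $\kappa>0$ such that, for every $b\notin\Sigma$, the set of $h\in\Omega$ with $\ell_{(b,h)}\le C\ell(b)$ has measure at least $\kappa$.*

*Proof.* By Bertini's theorem, the fibre of $\Sigma'$ over $b$ lies in a hypersurface of bounded degree. Such hypersurfaces form a compact family. Hence there is $\rho>0$ such that each of them misses a closed ball of radius $\rho$ contained in $\Omega$. Let $F(b)$ be the maximum, over all such balls, of the minimum of $\delta_{(b,h)}$ on the ball. Then $F$ is continuous, semialgebraic, and positive off $\Sigma$. So $F\ge\delta^A$. ∎

**Lemma 2.4.2.** *For a function $F\ge0$ and a form $\alpha$ on $X$, the means over $\Omega$ satisfy*

$$
\mathbb E\int_H F\le C\int_X F,\qquad \mathbb E\int_X\frac{F}{|h_0|}\le C\int_X F,\qquad \mathbb E\,\|\alpha\|^2_{X'}\le C\|\alpha\|_X^2 .
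$$

*Proof.* The first inequality is Crofton's formula. For fixed $x$, the numbers $h_0(x),h_1(x)$ are independent, with bounded densities on $\mathbb C$. So $|h_0(x)|^{-1}$ and $(|h_0(x)|^2+|h_1(x)|^2)^{-1}$ have bounded means. This gives the second inequality. For the third, pulling back to $X'$ does not increase pointwise norms, and it multiplies the volume form by at most $C(|h_0|^2+|h_1|^2)^{-1}$. ∎

## 3. Hodge theory of hyperplane sections

### 3.1. Vanishing cohomology

Let $i:H\to X$ be the inclusion. By the Lefschetz theorems [Voi], $i^*$ is bijective in degrees $k\le n-2$ and injective in degree $n-1$. Moreover

$$
H^{n-1}(H)=i^*H^{n-1}(X)\oplus H_{\rm van},
$$

where $H_{\rm van}$ is the annihilator of the first summand for the cup product. Both summands are Hodge substructures, and $H_{\rm van}$ is primitive. So the sum is also orthogonal for the Hodge norm.

In degrees $k\le n-1$, the map $i^*$ commutes with $\omega\wedge$ and preserves primitive classes. The Hodge–Riemann formula for the norm then gives

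$$
c\|\beta\|\le\|i^*\beta\|\le C\|\beta\|,\qquad \beta\in H^k(X). \tag{3.1}
$$

### 3.2. Restriction of eigenforms

**Proposition 3.2.1.** *Let $a$ be an eigenform on $X=X_b$ as in Lemma 2.2.1, of degree $k$ and eigenvalue $\lambda\le1$. Let $\mathcal U\subset\Omega$ have measure at least $\kappa>0$. Then there is a transversal $h\in\mathcal U$ such that*

$$
\|da|_H\|^2+\|da\|^2_{X'}\le C\lambda \tag{3.2}
$$

*and*

$$
1\le C\big(\lambda+\|w\|^2+\|\gamma\|^2\big). \tag{3.3}
$$

*Here $a|_H=z+w$ is the splitting (2.1), and $[z]=i^*\beta+\gamma$ with $\gamma\in H_{\rm van}$. If $k\le n-2$, then $\gamma=0$. The constant depends only on the family and on $\kappa$.*

*Proof.* Let $\beta_1,\dots,\beta_q$ be an orthonormal basis of the harmonic $k$-forms on $X$. By Lemma 2.4.2, each of the quantities

$$
\|a|_H\|^2,\quad \sum_j\|\beta_j|_H\|^2,\quad \frac{\|da|_H\|^2+\|da\|_{X'}^2}{\lambda},\quad \frac1{\sqrt\lambda}\int_X\frac{|da|\,(|a|+\sum_j|\beta_j|)}{|h_0|}
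$$

has bounded mean. By Markov's inequality, there is a transversal $h\in\mathcal U$ for which they are all at most $C$. This gives (3.2).

By the Poincaré–Lelong formula, the current of integration over $H$ is $\omega+dd^cg$, where $g$ is a constant multiple of $\log|h_0|$. Since $|dg|\le C/|h_0|$, every smooth $(2n-2)$-form $\Theta$ satisfies

$$
\Big|\int_H\Theta-\int_X\omega\wedge\Theta\Big|\le C\int_X\frac{|d\Theta|}{|h_0|}. \tag{3.4}
$$

Put $Q(\alpha,\alpha')=\int_H\alpha\wedge\bar\alpha'\wedge\omega^{n-1-k}$. Taking $\Theta=a\wedge\bar a\wedge\omega^{n-1-k}$ in (3.4), we get

$$
|Q(a,a)|\ge1-C\sqrt\lambda .
$$

Next take $\Theta=a\wedge\bar\beta_j\wedge\omega^{n-1-k}$. The form $\bar\beta_j\wedge\omega^{n-k}$ is harmonic, and $a$ is orthogonal to the harmonic forms. So $\int_X\omega\wedge\Theta=0$, and

$$
|Q(a,\beta_j)|\le C\sqrt\lambda .
$$

Represent $\beta$ by a harmonic form on $X$. We have $\|z\|,\|w\|\le\|a|_H\|\le C$. By (3.1), $\|\beta\|\le C$, and hence $\|\beta|_H\|\le C$. On closed forms, $Q$ depends only on the cohomology classes. Therefore

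$$
\begin{aligned}
Q(a,a)&=Q(z,z)+O(\|w\|)=Q(z,\beta)+O(\|w\|+\|\gamma\|)\\
&=Q(a,\beta)+O(\|w\|+\|\gamma\|)=O(\sqrt\lambda+\|w\|+\|\gamma\|).
\end{aligned}
$$

This proves (3.3). ∎

## 4. Analysis on the thin tube

In this section $s=(b,h)\in(B\times\Omega)\setminus\Sigma'$, and

$$
r=\delta_s^{A}.
$$

The exponent $A$ is large and depends only on the family. It is chosen after the constants $A_0,A_1,A_2$.

### 4.1. Product structure

**Lemma 4.1.1.** *There is a diffeomorphism $H\times\{|\xi|\le2r\}\to\pi^{-1}\{|\xi|\le2r\}$ over the disc that is the identity on $H$. In these coordinates the metric of $X'$ is within a factor $2$ of*

$$
g_H+e(x)|d\xi|^2,\qquad\text{where } c\le e\le\delta_s^{-A_2}.
$$

*Proof.* Over $\{|\xi|\le\delta_s/4\}$, let $W$ be the $(1,0)$ vector field orthogonal to the fibres with $d\xi(W)=1$. We have $|W|\ge c$. The suprema of $|W|$ and $|\nabla W|$ are semialgebraic and locally bounded in $s$. So they are at most a fixed power of $1/\delta_s$.

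Send $(x,\xi)$ to the image of $x$ under the time one flow of $\xi W+\overline{\xi W}$. By the linearised flow equation, the differential of this map differs from the parallel transport of its value at $\xi=0$ by at most $|\xi|$ times a fixed power of $1/\delta_s$. At $\xi=0$ the metric has the stated form. The claim follows for large $A$. ∎

Let $p$ be the projection of this tube onto $H$. Let $K$ be the radial homotopy operator, so that

$$
\alpha=p^*(\alpha|_H)+dK\alpha+Kd\alpha,\qquad |K\alpha|^2\le Cr^2\delta_s^{-A_2}\sup|\alpha|^2. \tag{4.1}
$$

Choose a smooth function $\psi(|\xi|)$ equal to $0$ for $|\xi|\le r^2$ and to $1$ for $|\xi|\ge r$, with $|d\psi|\le C/(|\xi|\log(1/r))$. Its Dirichlet integral in the plane is at most $C/\ell_s$. The Dirichlet integral is conformally invariant, so the factor $e(x)$ cancels, and

$$
\|d\psi\wedge p^*\alpha\|^2_{X'}\le\frac C{\ell_s}\|\alpha\|_H^2 \tag{4.2}
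$$

for every form $\alpha$ on $H$.

Let $a$ be an eigenform on $X$ with eigenvalue at most $1$. Apply Lemma 2.3.1 to $da$, and use (4.1) and (4.2). If $2A\ge A_1+A_2$, we obtain

$$
\|d\psi\wedge Kda\|_{X'}^2\le C\|da\|^2_X. \tag{4.3}
$$

### 4.2. The double cover

For $\eta\ne0$, let

$$
Y_\eta=\{(x,u)\in X\times\mathbb P^1:\ u_0u_1\,h_0(x)=(u_0^2+\eta u_1^2)\,h_1(x)\},
$$

with the metric induced by $\mathbb P^M\times\mathbb P^1$. With $u=u_0/u_1$, this is the pull back of $\pi$ by the map $\xi=u+\eta/u$. So $Y_\eta$ is a double cover of $X'$, branched along the fibres over $\xi=\pm2\sqrt\eta$. It is smooth when $2|\eta|^{1/2}\le\delta_s/4$.

Put $\eta=r^5$ and $Y=Y_\eta$. Over $U=\pi^{-1}\{|\xi|>r^2/2\}$ the cover has two sheets. On one of them $u=\xi(1+O(r))$. We identify $U$ with this sheet, and the identification is uniformly bi-Lipschitz. Extension by zero then defines

$$
\tau:H^{n-1}(H)\to H^n(Y),\qquad \tau[z]=[d\psi\wedge p^*z].
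$$

Let $\tau^\dagger:H^n(Y)\to H^{n-1}(H)$ be its transpose for Poincaré duality.

**Lemma 4.2.1.**

1. *$\|\tau^\dagger\|^2=\|\tau\|^2\le C/\ell_s$.*
2. *$\ker\tau=i^*H^{n-1}(X)$, and $\operatorname{im}\tau^\dagger=H_{\rm van}$.*
3. *The monodromy of $H^n(Y_\eta)$ around $\eta=0$ is $1+N$, where $N=\pm\tau\tau^\dagger$ and $N^2=0$.*

*Proof.* Part 1 is (4.2), applied to harmonic forms.

For part 2, if $\beta$ is a closed form on $X$, then $\tau(i^*\beta)=[d(\psi\beta)]=0$. Conversely, cover $Y$ by $Y_1=U$ and by the complement $Y_2$ of the part of $U$ where $|\xi|\ge3r/2$. The intersection $Y_1\cap Y_2$ is $H$ times an annulus. Each $Y_j$ is homotopy equivalent to $X'\setminus H$, compatibly with restriction to a fibre in the tube.

Up to sign, $\tau\gamma$ is the Mayer–Vietoris coboundary of $p^*\gamma$. So if $\tau\gamma=0$, then $\gamma$ is the restriction to a nearby fibre of a class on $X'\setminus H$. Deligne's theorem [Del, 3.2.18] says that a smooth projective variety and a Zariski open subset have the same image in the cohomology of any closed smooth subvariety contained in the subset. Hence $\gamma$ comes from

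$$
H^{n-1}(X')=H^{n-1}(X)\oplus H^{n-3}(Z).
$$

The second summand maps to $H^{n-1}(H)$ by the Gysin map. By the Lefschetz theorem, $H^{n-3}(Z)$ is restricted from $X$. Its Gysin image is therefore $\omega\wedge i^*H^{n-3}(X)$, which lies in $i^*H^{n-1}(X)$. This determines $\ker\tau$, and $\operatorname{im}\tau^\dagger$ is its annihilator.

For part 3, put $v=\eta/u$. The part of $Y_\eta$ over the tube is

$$
H\times\{uv=\eta,\ |u+v|\le2r\}.
$$

Outside the tube, the two sheets do not move with $\eta$. So the geometric monodromy is the identity of $H$ times a Dehn twist of the annulus. Let a class $\alpha$ restrict to $p^*\alpha_0+p^*\alpha_1\wedge d\theta/2\pi$ on this product, where $\theta=\arg u$. Its variation under the twist is $\pm\tau\alpha_1$, and Fubini's theorem gives $\alpha_1=\pm\tau^\dagger\alpha$. Finally $\tau^\dagger\tau=0$, since $d\psi\wedge p^*z$ is exact on the product. ∎

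### 4.3. Lower bound for the tube classes

**Proposition 4.3.1.** *For every $\gamma\in H_{\rm van}$ we have $\|\gamma\|^2\le C\,\ell_s\,\|\tau\gamma\|^2$.*

*Proof.* We first prove the following claim: every $v\in\operatorname{im}N$ can be written as

$$
v=Nv',\qquad \|v'\|\le C\ell_s\|v\|. \tag{4.4}
$$

Take a resolution of $B\times V\times V$ on which $\Sigma'$ pulls back to a normal crossing divisor, discarding the components that map into $\Sigma'$. Cover the compact preimage of $B\times\Omega$ by finitely many pieces of unit polydiscs. We may assume that in each polydisc the divisor is $t_1\cdots t_k=0$, and that the piece is

$$
|t_j|\le e^{-1}\quad(j\le k),\qquad e^{-2}\le|t_j|\le e^{-1}\quad(k<j\le m).
$$

This is arranged by translating and rescaling coordinates. We may also assume that each polydisc is relatively compact in a larger chart. On the polydisc, $\delta_s$ lies between constant multiples of two fixed positive powers of $|t_1\cdots t_k|$.

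Substitute

$$
\eta=c_0\,t_0\,(t_1\cdots t_k)^{A_0},
$$

with $c_0$ small and $A_0$ a large integer. Then $Y_\eta$ is smooth whenever $0<|t_j|<1$ for all $j\ge0$. Hence $H^n(Y_\eta)$, with its Lefschetz decomposition, is a polarised variation of Hodge structure on $(\mathbb D^*)^{m+1}$. Its monodromy is quasi-unipotent. We make it unipotent by extracting roots of $t_1,\dots,t_k$, which changes only the constants. The monodromy logarithm in $t_0$ is $N$.

Put $y_j=\log(1/|t_j|)$. On our piece, $y_1+\dots+y_m\le C\ell_s$, with $C$ independent of $A$. At $\eta=\delta_s^{5A}$ we have

$$
y_0=5A\ell_s-A_0(y_1+\dots+y_k)+\log c_0 .
$$

For large $A$ it follows that $\max_{j\ge1}y_j\le y_0\le C\ell_s$. Corollary A.1.2, applied to each ordering of $y_1,\dots,y_m$, proves (4.4).

Now let $\gamma\in H_{\rm van}=\operatorname{im}\tau^\dagger$. By Lemma 4.2.1, $\tau\gamma\in\operatorname{im}N$. Write $\tau\gamma=Nv'=\pm\tau\tau^\dagger v'$ as in (4.4). Both $\gamma$ and $\tau^\dagger v'$ lie in $H_{\rm van}$, on which $\tau$ is injective. Hence $\gamma=\pm\tau^\dagger v'$, and

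$$
\|\gamma\|\le C\ell_s^{-1/2}\|v'\|\le C\ell_s^{1/2}\|\tau\gamma\|. \qquad ∎
$$

## 5. The spectral gap

### 5.1. The logarithmic bound

**Theorem 5.1.1.** *For every projective family there is $c>0$ such that*

$$
\lambda(X_b)\ge\frac c{\ell(b)}\qquad\text{for all } b\in B\setminus\Sigma .
$$

*Proof.* We argue by induction on $n$, over all projective families. The case $n=0$ is empty. Let $n\ge1$. We may assume that $\lambda=\lambda(X_b)\le1$. Let $a$ be an eigenform for $\lambda$ as in Lemma 2.2.1, of degree $k$.

Apply Proposition 3.2.1 to the set of pencils in Lemma 2.4.1. We obtain $s=(b,h)$ with $\ell_s\le C\ell(b)$, for which (3.2) and (3.3) hold. The induction hypothesis for the family of hyperplane sections gives $\lambda(H)^{-1}\le C\ell_s$. By (2.1) and (3.2),

$$
\|w\|^2\le C\ell_s\lambda. \tag{5.1}
$$

If $k\le n-2$, then $\gamma=0$, and (3.3) finishes the proof.

Let $k=n-1$. Consider on $X'$ the closed form

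$$
\vartheta=d(\psi a)+d(d\psi\wedge Ka)-d\psi\wedge p^*z .
$$

The forms $\psi a$ and $d\psi\wedge Ka$ have compact support in $U$. So the extension of $\vartheta$ by zero to $Y$ represents $-\tau[z]$, which equals $-\tau\gamma$. By (4.1),

$$
\vartheta=\psi\,da+d\psi\wedge p^*w+d\psi\wedge Kda .
$$

Each of the three terms has squared norm at most $C\lambda$. For the first this is (3.2), for the second it is (4.2) with (5.1), and for the third it is (4.3). Thus $\|\tau\gamma\|^2\le C\lambda$, and Proposition 4.3.1 gives

$$
\|\gamma\|^2\le C\ell_s\lambda .
$$

Inserting this and (5.1) into (3.3), we get $1\le C\ell_s\lambda\le C\ell(b)\lambda$. ∎

**Remark 5.1.2.** The bound is optimal. On the conic $C_t=\{xy=t\}\subset\mathbb P^2$, take the function equal to $-1$ for $|x|\le|t|$, equal to $1$ for $|x|\ge1$, and linear in $\log|x|$ in between. It is odd under the isometry $x\leftrightarrow y$, so it has mean zero. Its norm is bounded below, and its Dirichlet integral is $8\pi/\log(1/|t|)$. So $C_t$ has a positive eigenvalue $O(1/\log(1/|t|))$, which occurs in degrees $0$, $1$ and $2$. It then occurs in every degree on $C_t\times\mathbb P^{n-1}$.

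### 5.2. Low degrees

**Theorem 5.2.1.** *Let a projective family be flat near a compact set $B_0\subset B$. Suppose that for each $b\in B_0$ the non smooth locus of the scheme $X_b$ has dimension at most $\sigma$, where $\sigma\ge0$. Then $\lambda_{n-\sigma-2}(X_b)\ge c$ for all $b\in B_0\setminus\Sigma$.*

*Proof.* We argue by induction on $\sigma$, starting from $\sigma=-1$, which means that all the fibres over $B_0$ are smooth. In that case Ehresmann's theorem and compactness give a uniform gap in every degree.

Let $\sigma\ge0$. By compactness it suffices to work near one point $b_0\in B_0$. A generic hyperplane contains no associated point of $X_{b_0}$. It is transversal to the smooth locus, and it meets the non smooth locus in dimension at most $\sigma-1$. For all nearby $b$ and all hyperplanes in a fixed compact neighbourhood of this one, the sections form a flat family with the same dimension bound. By induction, the smooth sections satisfy $\lambda_{n-\sigma-2}(H)\ge c$.

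Now let $\lambda\le1$ be a positive eigenvalue of $X_b$ in a degree at most $n-\sigma-2$. Its eigenform from Lemma 2.2.1 has degree $k\le n-\sigma-2\le n-2$. Apply Proposition 3.2.1 to the pencils whose $h_0$ lies in the above neighbourhood. Then $\gamma=0$ and $\|w\|^2\le C\lambda$, so (3.3) gives $\lambda\ge c$. ∎

### 5.3. Consequences

**Corollary 5.3.1.** *Let $\mathcal X\to\mathbb D$ be a projective morphism of complex spaces, smooth of pure relative dimension $n$ over $\mathbb D^*$. Give the fibres the metrics induced by any Hermitian metric on $\mathcal X$. Then $\lambda(X_t)\ge c/\log(1/|t|)$ for small $t\ne0$.*

*Proof.* After shrinking the disc, embed $\mathcal X$ in $\mathbb P^M\times\mathbb D$. The fibre metrics are uniformly equivalent to the Fubini–Study metrics. Taking the flat limit at $0$ gives a holomorphic map $b(t)$ from the disc to the Hilbert scheme, and $b(t)\notin\Sigma$ for $t\neq0$. So $\delta(b(t))\ge|t|^A$ for small $t$, and Theorem 5.1.1 applies. ∎

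**Corollary 5.3.2.** *Every exact form $\varphi$ on $X_b$ can be written as $du$, with $\|u\|\le C\ell(b)^{1/2}\|\varphi\|$. If $\varphi$ has pure type, then $\varphi=\partial\bar\partial\chi$, with $\|\chi\|\le C\ell(b)\|\varphi\|$.*

*Proof.* Take $u=d^*\Delta^{-1}\varphi$, and take for $\chi$ a universal multiple of $\bar\partial^*\partial^*\Delta^{-2}\varphi$. ∎

**Corollary 5.3.3.** *Suppose that the family is defined over $\mathbb Q$, and let $\operatorname{ht}$ be the absolute logarithmic Weil height on $B$. For every number field $F$ and every $b\in(B\setminus\Sigma)(F)$,*

$$
\frac1{[F:\mathbb Q]}\sum_{\iota:F\to\mathbb C}\frac1{\lambda(X_{\iota b})}\le C\big(1+\operatorname{ht}(b)\big).
$$

*In particular, a smooth hypersurface of fixed degree and dimension, with integer coefficients bounded by $R$, has $\lambda\ge c/\log(2R)$.*

*Proof.* Fix finitely many integral forms of degree $e$ that define $\Sigma$. Choose one of them, $f$, with $f(b)\ne0$. At each place $v$ put

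$$
\mu_v=\log\big(\max_j|b_j|_v^e/|f(b)|_v\big).
$$

Then $\mu_v\ge0$ at the finite places, and $\ell(\iota b)\le\mu_\iota+C$ at the infinite ones. By the product formula, the normalised sum of all the $\mu_v$ is $e\operatorname{ht}(b)$. Now apply Theorem 5.1.1. ∎

## 6. Isolated singularities

### 6.1. The small eigenvalues

Let $f:\mathcal X\to\mathbb D$ be a projective morphism from a complex manifold of dimension $n+1\ge2$, with a Hermitian metric. Assume that $f$ has finitely many critical points, all on $X_0$. Let $X_0^{\rm reg}$ be their complement in $X_0$, and put

$$
\ell=\log(1/|t|),\qquad m=b_{n-1}(X_0^{\rm reg})-b_{n-1}(X_t).
$$

**Theorem 6.1.1.** *There are $c,C>0$ such that, for small $t\ne0$, all the positive eigenvalues of $\Delta$ on $X_t$ below $c$ lie in $[c/\ell,\,C/\ell]$. Their number is $m$ in degrees $n\pm1$, is $2m$ in degree $n$, and is zero in all other degrees.*

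For example, $m=2$ when cubic surfaces degenerate to the cone over a smooth plane cubic. Also $m=1$ when quadric threefolds degenerate to the cone over a smooth quadric surface. In both cases the Laplacian on functions has a uniform gap.

By Section 2.2 we may use the Fubini–Study metric. Choose concentric Milnor balls $D_1\Subset D_2\Subset D_3$ around each critical point. For small $t$, Ehresmann's theorem identifies the *cores* $X_t\setminus\bigcup D_1$ with a fixed compact manifold with boundary, and the metrics are uniformly equivalent. We choose the identification to preserve the radii in the shells $D_3\setminus D_1$. The core is homotopy equivalent to $X_0^{\rm reg}$.

### 6.2. A local lemma

**Lemma 6.2.1.** *Let $\zeta$ be a fixed closed $n$-form on the core, with compact support in the open shell between $D_1$ and $D_2$. Then $\zeta=Z+dP$ on $X_t$, where $Z$ and $P$ have compact support in $F=X_t\cap D_3$, and $\|Z\|^2\le C/\ell$.*

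*Proof.* We use the projective model of Brieskorn and Scherk [Sche]. In suitable local coordinates, which we may use to define the balls, $f$ is a polynomial with two properties:

- the projective closure $Y_0$ of $\{f=0\}$ has no other singular point;
- for the closures $Y_t$ of the nearby fibres, $H^n(Y_t)\to H^n(F)$ is surjective.

By duality, $H^n_c(F)\to H^n(Y_t)$ is injective. The metrics that $F$ receives from $X_t$ and from $Y_t$ are uniformly equivalent.

Let $T$ be the monodromy of $H^n(Y_t)$. The class $[\zeta]$ is $T$-invariant, since $\zeta$ is defined simultaneously on all the fibres. The total space of the family $Y_t$ is smooth. By the local invariant cycle theorem [BBD, 6.2.9], every invariant class extends to the total space over a small disc. Such a class vanishes on $F$, because $F$ lies in a contractible subset of that space. So $[\zeta]$ is orthogonal to $\ker(T-1)$, and hence

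$$
[\zeta]\in\ker(T-1)\cap\operatorname{im}(T-1).
$$

By Corollary A.1.3, its harmonic representative $Z_0$ satisfies $\|Z_0\|^2\le C/\ell$.

The form $Z_0$ is exact on $Y_t\setminus D_2$. These are compact manifolds with boundary and with uniformly equivalent metrics. So $Z_0=dP_0$ there, with $\|P_0\|\le C\|Z_0\|$. Let $\chi$ be a fixed cut off function that vanishes near $\overline{D_2}$ and equals $1$ outside a compact subset of $D_3$. Then

$$
Z=Z_0-d(\chi P_0)
$$

has compact support in $F$, and $\|Z\|^2\le C/\ell$. It is cohomologous to $\zeta$ on $Y_t$. By injectivity, it is cohomologous to $\zeta$ in $H^n_c(F)$. ∎

### 6.3. Proof of Theorem 6.1.1

Put $q=b_{n-1}(X_0^{\rm reg})$.

*At least $q$ eigenvalues in degree $n-1$ are $O(1/\ell)$.* Represent $H^{n-1}(X_0^{\rm reg})$ by a fixed $q$-dimensional space of closed forms $\alpha$ on the core. Let $\chi$ vanish near the balls $\overline{D_1}$ and equal $1$ outside compact subsets of the balls $D_2$. Apply Lemma 6.2.1 to $d\chi\wedge\alpha$ in each shell, for $\alpha$ in a basis. Subtracting the resulting forms $P$ from $\chi\alpha$, we get forms $a_\alpha$, linear in $\alpha$, such that

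$$
a_\alpha=\alpha\ \text{ outside the balls } D_3,\qquad \|da_\alpha\|^2\le C\|\alpha\|^2/\ell .
$$

Project $a_\alpha$ onto the coclosed forms. This changes neither $da_\alpha$ nor the integrals of $a_\alpha$ against closed forms supported outside the balls $D_3$. A fixed finite set of these integrals determines $\alpha$, by Poincaré duality. So the projection has norm at least $c\|\alpha\|$. By the min-max principle, $\Delta$ has at least $q$ eigenvalues not exceeding $C/\ell$ on coclosed $(n-1)$-forms, counting the eigenvalue zero.

*At most $q$ eigenvalues in degree $n-1$ are below a fixed $\epsilon$.* Let $E$ be the span of the $(n-1)$-eigenforms with eigenvalue at most $\epsilon$. On the core, write $a\in E$ as $z+w$, where $z$ is its orthogonal projection onto the closed forms. Then $\|w\|\le C\sqrt\epsilon\,\|a\|$. We show that the map $a\mapsto[z]\in H^{n-1}(X_0^{\rm reg})$ is injective.

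Suppose that $z=dv$. We may take $\|v\|\le C\|a\|$. The map $\omega\wedge$ is an isomorphism from $(n-1)$-forms to $(n+1)$-forms, and it commutes with $\Delta$. So $\star\bar a=\omega\wedge a'$ for some $a'\in E$ with $\|a'\|\le C\|a\|$.

Cutting off local potentials, write $\omega=\omega'+dd^c\phi$, where $\phi$ is smooth on $\mathcal X$ and $\omega'$ vanishes on the balls $D_2$. Integrating by parts twice, we obtain

$$
\begin{aligned}
\|a\|^2&=\int a\wedge a'\wedge\omega=\int (dv+w)\wedge a'\wedge\omega'+O(\sqrt\epsilon\,\|a\|^2)\\
&=\pm\int v\wedge da'\wedge\omega'+O(\sqrt\epsilon\,\|a\|^2)=O(\sqrt\epsilon\,\|a\|^2).
\end{aligned}
$$

For small $\epsilon$ this forces $a=0$. Thus $\dim E\le q$.

*Conclusion.* For small $t$, the space $E$ has dimension $q$. It consists of coclosed forms with eigenvalues at most $C/\ell$. Exactly $m$ of these eigenvalues are positive, and they are at least $c/\ell$ by Corollary 5.3.1.

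By Theorem 5.2.1 with $\sigma=0$, there are no small eigenvalues in degrees at most $n-2$. The Hodge star gives the corresponding statements in degrees at least $n+1$. In degree $n$, the exact eigenforms with small eigenvalue span $dE$, and the coexact ones span $\star dE$. Each of these spaces has dimension $m$. ∎

## Appendix A. Asymptotics of Hodge norms

### A.1. The norm estimates

Consider a polarised real variation of Hodge structure on $(\mathbb D^*)^{m+1}$, with unipotent monodromy and monodromy logarithms $N_0,\dots,N_m$. Write $t_j=e^{-y_j+ix_j}$, with $0\le x_j\le2\pi$. Let $\mathcal V$ be the space of multivalued flat sections, with a fixed norm $|\cdot|$.

**Theorem A.1.1** (Cattani–Kaplan–Schmid, Kashiwara). *There is a grading $\mathcal V=\bigoplus_{l\in\mathbb Z^{m+1}}\mathcal V_l$ such that $N_0\mathcal V_l\subset\mathcal V_{l-(2,\dots,2)}$. On the region $y_0\ge y_1\ge\dots\ge y_m\ge1$, the Hodge norm satisfies*

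$$
\|v\|^2\asymp\sum_l\Big(\frac{y_0}{y_1}\Big)^{l_0}\cdots\Big(\frac{y_{m-1}}{y_m}\Big)^{l_{m-1}}y_m^{\,l_m}\,|v_l|^2 .
$$

The grading is given by the commuting $\mathfrak{sl}_2$ triples of [CKS, Theorem 4.20]. The first triple has nilpotent element $N_0$, and $l_j$ is the sum of the weights for the triples $0,\dots,j$. The estimate is [CKS, Theorem 5.21] and [Kas, Theorem 3.4.1]. Its form for sums of homogeneous vectors follows from the homogeneous case: the upper bound by the triangle inequality, and the lower bound by duality.

**Corollary A.1.2.** *On this region, every $v\in\operatorname{im}N_0$ equals $N_0v'$ for some $v'$ with $\|v'\|\le Cy_0\|v\|$.*

*Proof.* Fix a right inverse of $N_0$ on its image that is homogeneous of degree $(2,\dots,2)$. It multiplies each weight in the theorem by $(y_0/y_1)^2\cdots y_m^2=y_0^2$. ∎

**Corollary A.1.3** (Schmid [Schm]). *In one variable, let the monodromy $T$ be quasi-unipotent. If $v\in\ker(T-1)\cap\operatorname{im}(T-1)$, then $\|v\|^2\le C/\log(1/|t|)$ for small $t$.*

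*Proof.* Pass to a finite cover on which the monodromy is unipotent, with logarithm $N$. Then $v\in\ker N\cap\operatorname{im}N$. So $v$ has only negative $\mathfrak{sl}_2$ weights, and the theorem applies with $m=0$. ∎
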